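\documentclass[11pt,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert#1\rVert}
\renewcommand{\phi}{\varphi}
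\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\dv}{div}

\title[An all-time geodesic approximation for monopoles]{An all-time geodesic approximation for the scattering of monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a solution of the hyperbolic Yang--Mills--Higgs equations which starts slowly along a neutral scattering geodesic of a monopole moduli space follows that geodesic for all time. This holds for every connected, simply connected, compact, semisimple gauge group with maximal symmetry breaking. In particular, the right-angle scattering predicted by Atiyah and Hitchin takes place in the field theory and is elastic to leading order. The main step is a positivity property of the stress-energy tensor, obtained from a parametrix which treats the centraliser of the Higgs field and its complement separately.\\
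\textit{Keywords}: Gauge theory, monopoles, geodesic approximation, soliton scattering
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview}

Monopoles on $\RR^3$ are static solutions of the Yang--Mills--Higgs equations on Minkowski space. Manton proposed that slowly moving monopoles follow geodesics of the $L^2$ metric on their moduli space \cite{Man82}. Atiyah and Hitchin computed this metric for two $\SU(2)$-monopoles and deduced how they should scatter \cite{AH85,AH88}. Their best known prediction is that after a head-on collision the monopoles leave at right angles to the line along which they came. This picture is supported by formal estimates of the radiation \cite{MS88} and by simulations \cite{BDSV25}.

Stuart justified the approximation for $\SU(2)$ on time intervals of length of order $1/\eps$, where $\eps$ is the initial speed \cite{Stu94}; see also his survey \cite{Stu07}. On such an interval the monopoles travel a bounded distance. Scattering, however, concerns the limits $t\to\pm\infty$, and Stuart's theorem leaves open whether the monopoles escape to infinity and whether they keep their directions and speeds. All-time descriptions of collisions are known for some non-integrable equations in one space dimension \cite{MM11,Mou22}, but we know of none for monopoles.

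There are two difficulties. Radiation of energy $\eps^2$ lying between monopoles at distance $\eps t$ could exert a force of order $\eps/t$, which is not integrable in time. Moreover, the fields which commute with the Higgs field are massless, so there is no spectral gap and the monopoles have Coulomb tails which are not small with $\eps$.

Our aim is to prove the approximation for all time. The key idea comes from Mendizabal's construction of monopole moduli spaces \cite{Men24}, which builds on Kottke's work \cite{Kot15}. There, the adjoint bundle is split into the centraliser of the mass and its complement. The linearised operator is analysed by scale-invariant methods (the b calculus) on the former and by translation-invariant methods (the scattering calculus) on the latter, and the two are joined in hybrid spaces with good multiplication properties. We make this splitting along a time-dependent solution, with estimates that depend only on conserved quantities. It gives a hybrid parametrix, with which we show that the stress-energy tensor is non-negative away from the monopoles, up to a time derivative and a small error. Radiation can therefore only push the monopoles apart, and conservation of energy leaves no room for a significant push.

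Some other ingredients have precedents. The norm in Subsection~\ref{ss:hybrid} is due to Taubes \cite{Tau83} and was used by Stuart. Almost monotone localised momenta were used for multi-solitons by Martel, Merle and Tsai \cite{MMT06}. Our convex functions, including the maximisation in Subsection~\ref{ss:late}, are inspired by Graf's construction in $N$-body scattering \cite{Gra90}.

In Section~\ref{s:dyn} we set up the equations and define the geodesics we consider. Section~\ref{s:frame} constructs the splitting and Section~\ref{s:lin} uses it to study the linearised operator and the stress-energy tensor. In Section~\ref{s:main} we complete the proof and discuss two monopoles.

The main result is Theorem~\ref{t:main}. Call a geodesic a \emph{neutral scattering geodesic} if it breaks up into lumps with distinct velocities and all its kinetic energy ends up in their translational motion (Definition~\ref{d:scat}). For such geodesics we obtain the following.

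\begin{theorem*}
Let $G$ be a connected, simply connected, compact, semisimple Lie group, and let $\gamma$ be a neutral scattering geodesic in a moduli space of $G$-monopoles with maximal symmetry breaking. Let $e_{\gamma(\tau)}$ be the energy density of $\gamma(\tau)$, and let $e_\eps$ be that of the solution of the Yang--Mills--Higgs equations with initial position $\gamma(0)$ and velocity $\eps\gamma'(0)$. Then
\begin{equation}
\lim_{\eps\to0}\;\sup_{t\ge0}\;\sup_f\;\Bigl|\int_{\RR^3}f\Bigl(\frac{x}{1+\eps t}\Bigr)\bigl(e_\eps(t,x)-e_{\gamma(\eps t)}(x)\bigr)\,dx\Bigr|=0\,,
\end{equation}
where $f$ ranges over the $1$-Lipschitz functions bounded by $1$.
\end{theorem*}

Negative times follow by time reversal. We also show that only $o(\eps^2)$ of the kinetic energy is ever lost. The theorem covers the planar scattering of two $\SU(2)$-monopoles with any impact parameter (Corollary~\ref{c:AH}). If the outgoing monopoles carry small electric charges, we obtain an all-time bound proportional to those charges rather than convergence. We make no all-time claim for large electric charges or for non-maximal symmetry breaking.

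\subsection{Notation}

We fix $G$ as above, an invariant inner product on its Lie algebra $\fg$, a maximal toral subalgebra $\ft$ and a regular element $\mu\in\ft$, the mass. Its adjoint orbit is $\cO$.

A pair $\A=(A,\Phi)$ on the trivial bundle over $\RR^3$ is regarded as a connection on $\RR^4$ independent of $x_4$, so that $\nabla_4=[\Phi,\cdot\,]$. Forms are forms on $\RR^4$ independent of $x_4$, and integrals are over $\RR^3$. The indices $a,b,c$ run over $1,\dots,4$, the indices $i,l$ over $1,2,3$ and the indices $I,J$ over $0,\dots,3$, where $x_0=t$. Repeated indices of these kinds are summed. We write $F$ for the curvature of $\A$, and $d$, $d^*$ and $\Delta=-\nabla_a\nabla_a$ for its covariant operators. Their flat versions are $d_0$, $d_0^*$ and $\Delta_0\geq0$. We orient $\RR^4$ so that the Bogomolny equation is $F^+=0$. The symbol $\{X,Y\}$ denotes any constant linear combination of brackets of components of $X$ and $Y$.

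The $L^p$ norm is $\nm{\cdot}_p$. The $L^2$ norm and pairing are $\nm{\cdot}$ and $(\cdot,\cdot)$, and the pointwise pairing is $\langle\cdot,\cdot\rangle$. The norms of the spaces $H^s$ use all four covariant derivatives, and $H^\infty=\bigcap_sH^s$. By Kato's inequality, the Sobolev inequalities hold with constants independent of $\A$.

\section{Monopoles and their dynamics}\label{s:dyn}

We first describe the field equations and the solutions we work with. We then turn to geodesics.

\subsection{The field equations}

In temporal gauge, with $E=\dot\A$, the Yang--Mills--Higgs equations and the Bianchi identity give
\begin{equation}\label{e:ymh}
\dot E=-d^*F=-2d^*F^+\,,\qquad \dot F=dE\,,\qquad d^*E=0\,.
\end{equation}
We also write $\nabla_0=\partial_t$ and $F_{0a}=E_a$. The stress-energy tensor is
\begin{equation}
\begin{gathered}
T^{00}=e=\tfrac12(|E|^2+|F|^2)\,,\qquad T^{0i}=P_i=-\langle\iota_iF,E\rangle\,,\\
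T^{il}=\langle\iota_iF,\iota_lF\rangle-\langle E_i,E_l\rangle+\tfrac12\delta_{il}(|E|^2-|F|^2)\,.
\end{gathered}
\end{equation}
It satisfies $\partial_IT^{IJ}=0$ and $|P|\le|E||F|\le e$, so energy propagates with speed at most $1$. For a unit vector $\nu$ we have
\begin{equation}\label{e:alg}
|\iota_\nu F|^2-\tfrac12|F|^2=2\langle\iota_\nu F^+,\iota_\nu F^-\rangle\,,\qquad e=\tfrac12|E|^2+|F^+|^2+\dv\langle\star F_A,\Phi\rangle\,.
\end{equation}
The quantities $\int e$, $\int P$ and $\nm E^2+2\nm{F^+}^2$ are conserved.

We use global existence in the following form. Suppose that $\A(0)$ and all its derivatives are bounded, that $E(0),F(0)\in H^\infty$ and that $d^*E(0)=0$. Then there is a unique solution with $\A-\A(0)\in C^\infty(\RR;H^\infty)$. Indeed, $(\A-\A(0),E,F)$ solves a semilinear symmetric hyperbolic system, whose solutions persist while $E$ and $F$ stay bounded, and the light cone estimate of Eardley and Moncrief bounds them on finite time intervals \cite{EM82,BO86}.

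\begin{definition}
Fix a constant $\Lambda$. Such a solution has \emph{size} $\eps\in(0,1]$ if, at $t=0$, we have $\dist(\Phi,\cO)\in L^6$ and
\begin{equation}\label{e:size}
\nm F_{L^2(|x|\ge R)}+\eps^{-1}\nm{(E,F^+)}_{L^2(|x|\ge R)}\le\Lambda(1+R)^{-1/2}\qquad\text{for all }R\ge0\,.
\end{equation}
\end{definition}

From now on we consider solutions of size $\eps$ at times $t\ge0$. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $G$, $\mu$ and $\Lambda$, but never on $\eps$ or $t$. After doubling $\Lambda$, a solution of size $\eps$ also has size $1$ for either orientation of $\RR^4$.

The conservation laws and the Sobolev inequality give
\begin{equation}
\nm F+\nm{\dist(\Phi,\cO)}_6\lesssim1\,,\qquad\nm E+\nm{F^+}\lesssim\eps\,.
\end{equation}
If $\chi$ vanishes for $|x|\le R/2$, equals $1$ for $|x|\ge R$ and has gradient $O(1/R)$, then $\frac{d}{dt}\int\chi^2e\lesssim\eps R^{-1}(\int\chi^2e)^{1/2}$. Hence
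\begin{equation}\label{e:tail}
\nm{(E,F)(t)}_{L^2(|x|\ge R)}\lesssim R^{-1/2}+\eps t/R\,.
\end{equation}

\subsection{Scattering geodesics}

We use the following facts about the moduli space $\cM$ of framed monopoles of mass $\mu$ and a fixed charge \cite[Secs.~4 and~5]{Men24}. It is a smooth manifold, obtained as the quotient of a Banach manifold of monopoles by a Banach Lie group, with slices given by the Coulomb gauge. Differences of these monopoles lie in a hybrid Sobolev space, which can be chosen to embed in $H^3$. Each point has a smooth representative $m$ which differs from an Abelian model by a polyhomogeneous term of order $|x|^{-2}$. The tangent space is the kernel of $(d_m^+,d_m^*)$ with the $L^2$ metric, and its elements are polyhomogeneous of order $|x|^{-2}$. By elliptic regularity in the b and scattering calculuses, this is the whole $L^2$ kernel.

A geodesic $\gamma\colon[0,\infty)\to\cM$ therefore has a horizontal lift $m(\tau)$ starting at such a representative. Its velocity $u=m'$ is a $C^1$ curve in $H^3$ with
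\begin{equation}\label{e:geo}
d_m^+u=0\,,\qquad d_m^*u=0\,,\qquad u'\perp\ker_{L^2}(d_m^+,d_m^*)\,.
\end{equation}
The densities $e_m=\frac12|F_m|^2$ and $(P_m)_i=-\langle\iota_iF_m,u\rangle$ satisfy $\partial_\tau e_m+\dv P_m=0$.

Given a density $e$, let $[e]_\tau$ be the push-forward of $e\,dx$ by $x\mapsto x/(1+\tau)$. We measure the distance between finite measures by testing against $1$-Lipschitz functions bounded by $1$.

\begin{definition}\label{d:scat}
We call $\gamma$ a \emph{scattering geodesic} if $[e_{m(\tau)}]_\tau\to\sum_{j=1}^kM_j\delta_{v_j}$ as $\tau\to\infty$, for some $M_j>0$ and distinct $v_j\in\RR^3$. Its \emph{defect} $q\ge0$ is given by
\begin{equation}
q^2=\nm u^2-\sum_jM_j|v_j|^2\,,
\end{equation}
and we call $\gamma$ \emph{neutral} if $q=0$.
\end{definition}

Thus $q^2/2$ is the kinetic energy left in internal motion. For single $\SU(2)$-monopoles this motion is the rotation of their phases, that is, their electric charge.

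\begin{lemma}\label{l:geomom}
Let $\gamma$ be a scattering geodesic and let $r>0$ be such that the balls $B(v_j,8r)$ are disjoint. Then
\begin{equation}
\limsup_{\tau\to\infty}\sum_j\int_{B(\tau v_j,4r\tau)}v_j\cdot P_m\ge\sum_jM_j|v_j|^2\,.
\end{equation}
\end{lemma}
\begin{proof}
Take $f\in C_c^\infty$ with $f(y)=v_j\cdot y$ on each $B(v_j,4r)$, and put $h(\tau)=\tau\int f(x/\tau)e_m$. Then $h(\tau)/\tau$ tends to the right-hand side. The energy outside the balls tends to $0$, so $h'(\tau)$ differs by $o(1)$ from the sum on the left.
\end{proof}

By the Cauchy--Schwarz inequality and \eqref{e:alg}, the lemma also shows that $q^2\ge0$.

\begin{definition}
A family of solutions $\A_\eps$ of size $\eps$ is \emph{launched along} $\gamma$ if, at $t=0$, we have $\A_\eps-m\in H^\infty$ and
\begin{equation}\label{e:launch}
\nm{\A_\eps-m}+\eps^{-1}\nm{E-\eps u}+\eps^{-1}\nm{F^+}\to0\qquad\text{as }\eps\to0\,.
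\end{equation}
\end{definition}

The basic example is $\A_\eps(0)=m(0)$ and $E(0)=\eps u(0)$.

\section{Analytical framework}\label{s:frame}

We now split the adjoint bundle along a solution. We then derive the multiplication properties of the associated spaces and two facts about the massless components.

\subsection{The splitting}

The energy does not control $\Phi$ pointwise, so we first smooth it. Put
\begin{equation}
\zeta=(1+\Delta)^{-1}\Delta\Phi\,,\qquad\tPhi=\Phi-\zeta\,,
\end{equation}
so that $(1+\Delta)\tPhi=\Phi$ and $\Delta\tPhi=\zeta$.

\begin{lemma}\label{l:smooth}
We have $\nm\zeta_{H^1}\lesssim\eps$ and $\nm\tPhi_\infty\lesssim1$. For $0\le p\le4$ and any bounded Lipschitz function $\chi$,
\begin{equation}\label{e:Z}
\nm{\chi\nabla_p\tPhi}_{H^1}\lesssim\sum_a\bigl(\nm{\chi F_{pa}}+\nm{\partial\chi}_\infty\nm{F_{pa}}\bigr)\,.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from $\Delta\Phi=-2\nabla_aF^+_{a4}$. Kato's inequality gives $(1+\Delta_0)|\tPhi|\le|\mu|+\dist(\Phi,\cO)$, and the kernel of $(1+\Delta_0)^{-1}$ lies in $L^1\cap L^{6/5}$. This gives the second.

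The sections $Z_p=\nabla_p\tPhi$ satisfy
\[
(1+\Delta)Z_p=F_{p4}-\nabla_a[F_{ap},\tPhi]-[F_{ap},Z_a]\,.
\]
Pairing with $Z_p$ for $p\ge1$ gives $\nm{\nabla\tPhi}_{H^1}\lesssim1+\nm{\nabla\tPhi}_3$. Since $\nm{\nabla\tPhi}\lesssim1$, interpolation shows that both sides are bounded. Pairing with $\chi^2Z_p$ now gives \eqref{e:Z}, first for $\chi=1$ and then in general.
\end{proof}

Fix $\delta_0>0$ such that every $\xi\in\fg$ within $4\delta_0$ of $\cO$ is regular. Write such an element as $\xi=\Ad_gh(\xi)$, with $h(\xi)$ in the Weyl chamber of $\mu$. Let $\vartheta\colon\fg\to[0,1]$ be smooth and invariant, equal to $1$ within $2\delta_0$ of $\cO$ and to $0$ beyond $3\delta_0$. Then $\xi\mapsto\vartheta(\xi)\Ad_g|_\ft$ is a smooth equivariant map $\fg\to\operatorname{Hom}(\ft,\fg)$.

\begin{definition}
Let $n$ be the value of this map at $\tPhi$. The \emph{massless} and \emph{massive components} of a section $X$ are
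\begin{equation}
X^\circ=n^*X\,,\qquad X^\perp=X-nX^\circ\,.
\end{equation}
The \emph{core} is the set $K=\{\dist(\tPhi,\cO)\ge\delta_0\}$.
\end{definition}

The image of $n$ is Abelian everywhere, and $n^*n=\vartheta(\tPhi)^2$. Off the core, $n$ is an isometry onto the centraliser of $\tPhi$, and
\begin{equation}\label{e:offK}
n^*\nabla_pn=0\,,\qquad|X^\perp|\lesssim|[\tPhi,X]|\,.
\end{equation}
By Lemma~\ref{l:smooth}, the function $\dist(\tPhi,\cO)$ is bounded in $W^{1,6}$, and hence in $C^{1/2}$. So $K$ is covered by boundedly many unit balls.

Given a centre $x_0$ and a radius $\ell\ge1$, we write $B_r=B(x_0,r)$ and
\begin{equation}
\eta=\nm{(E,F)}_{L^2(B_{20\ell})}+\ell^{-1/2}\,,\qquad\theta=\min(\eps,\eta)\,.
\end{equation}
Note that $\eps\ell^{-1/2}\le\eps\eta\lesssim\theta$. The chain rule gives $|\nabla_pn|\lesssim|Z_p|$ and $|\partial_t\nabla n|\lesssim|\nabla Z_0|+|E|+|Z_0||\nabla\tPhi|$. Therefore
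\begin{equation}\label{e:coef}
\begin{aligned}
\nm F+\nm{\nabla n}_{L^2\cap L^3}&\lesssim1\text{ on }\RR^3\,,&&\lesssim\eta\text{ on }B_{10\ell}\,,\\
\nm E+\nm{\dot n}_{L^2\cap L^3}+\nm{\partial_t\nabla n}&\lesssim\eps\text{ on }\RR^3\,,&&\lesssim\theta\text{ on }B_{10\ell}\,.
\end{aligned}
\end{equation}

On $B_{10\ell}$, the function $\dist(\tPhi,\cO)$ has mean $O(\ell^{-1/2})$, and its gradient is $O(\eta)$ in $L^2\cap L^6$. By the Sobolev--Poincar\'e and Morrey inequalities it is $O(\eta)$ pointwise. We can thus fix $\eta_0\in(0,1)$ such that $\eta\le\eta_0$ implies $K\cap B_{10\ell}=\emptyset$.

\begin{definition}
The ball $B_\ell$ is \emph{quiet} at a given time if $\eta\le\eta_0$.
\end{definition}

\subsection{Hybrid spaces}\label{ss:hybrid}

Let $\cH\subset L^6$ be the completion of the compactly supported sections in the norm $\nm X_\cH=\nm{\nabla X}$, and let $\nm\cdot_*$ be the dual norm. This is a homogeneous Sobolev space in the massless directions and an inhomogeneous one in the massive directions.

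\begin{lemma}\label{l:hyb}
For $X,Y\in\cH$ we have
\begin{gather}
\nm{X^\perp}+\nm{X^\perp}_3\lesssim\nm X_\cH\,,\qquad\nm{[X,Y]}\lesssim\nm X_\cH\nm Y_\cH\,,\label{e:mult}\\
\nm{\nabla^2X}+\nm X_\infty\lesssim\nm{\Delta X}+\nm X_\cH\,.\label{e:ell}
\end{gather}
The operator $L=\Delta+nn^*$ has a uniformly bounded inverse $H^{-1}\to H^1$ and $L^2\to H^2$.
\end{lemma}
\begin{proof}
Off $K$ we have $|X^\perp|\lesssim|\nabla_4X|+|\zeta||X|$, with $\zeta$ bounded in $L^3$. Since $K$ has bounded measure, this bounds $X^\perp$ in $L^2$, and hence in $L^3$. The product estimate follows because $[nX^\circ,nY^\circ]=0$.

Commuting derivatives gives
\[
\nm{\nabla^2X}^2\lesssim\nm{\Delta X}^2+\nm F\bigl(\nm{\nabla X}_4^2+\nm X_\infty\nm{\nabla^2X}\bigr)\,.
\]
Together with $\nm{\nabla X}_4^2\lesssim\nm{\nabla X}^{1/2}\nm{\nabla^2X}^{3/2}$ and $\nm X_\infty^2\lesssim\nm{\nabla X}\nm{\nabla^2X}$, this proves \eqref{e:ell}. Lastly, $(LX,X)=\nm X_\cH^2+\nm{X^\circ}^2\gtrsim\nm X_{H^1}^2$, and \eqref{e:ell} gives the $H^2$ bound.
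\end{proof}

By duality, $\nm X_*\lesssim\nm X_{6/5}$ always, and $\nm X_*\lesssim\nm X$ if $X^\circ=0$ off $K$. Multiplication by a cutoff function adapted to a ball is uniformly bounded on $\cH$. Since $\A-\A(0)\in C^\infty(\RR;H^\infty)$, the topologies of these spaces do not depend on time, and $n$ and $L^{-1}$ depend smoothly on time. This justifies the differentiations below.

\subsection{Low frequencies}

Localising a massless field to a ball of radius $\ell$ is harmless only if the field has little energy at wavelength $\ell$. We now prove this for $E^\circ$. We fix the exponent $\alpha=1/36$.

\begin{lemma}\label{l:low}
If $\ell\ge1$ and $\eps t\le\ell^2$, then every $\ft$-valued $1$-form $f$ satisfies
\begin{equation}\label{e:low}
|(E^\circ,f)|\lesssim\eps\ell^{-\alpha}\bigl(\ell\nm{\partial f}+\ell^{-3/10}\nm f_{5/3}\bigr)\,.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{e:ymh}, the field $\Psi=(E^\circ,\sqrt2(F^+)^\circ,0)$, with values in $(\Lambda^1\oplus\Lambda^+\oplus\Lambda^0)\otimes\ft$, solves
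\[
\dot\Psi=\mathcal D\Psi+\sigma\,,\qquad\mathcal D=\begin{pmatrix}0&-D_0^*\\D_0&0\end{pmatrix},\qquad D_0=(\sqrt2d_0^+,d_0^*)\,,
\]
where $\mathcal D^2=-\Delta_0$ and $|\sigma|\lesssim(|E|+|F^+|)(|\nabla n|+|\dot n|)$. By \eqref{e:tail} and \eqref{e:Z}, at all times in $[0,t]$ we have
\[
\nm\sigma_{L^1(|x|\ge R)}\lesssim\eps\min(1,\ell^2R^{-1/2})\,.
\]

Let $\mathcal J$ be convolution with a radial mollifier of radius $1/\lambda$, where $\lambda=\ell^{\alpha-1}$. By Kirchhoff's formula, the kernel of $\mathcal Je^{s\mathcal D}$ is $O(\lambda^3/(1+\lambda s))$ and is supported within $1/\lambda$ of the sphere of radius $s$. The contribution of $\sigma$ to $\mathcal J\Psi(t,x)$ is therefore at most a constant times
\[
\eps\int_0^\infty\frac{\lambda^3}{1+\lambda s}\min\bigl(1,\ell^2\bigl|s-|x|\bigr|^{-1/2}\bigr)\,ds\lesssim\eps\lambda^2\log(2\ell)\lesssim\eps\lambda^{9/5}\,.
\]
Summing \eqref{e:size} over dyadic shells gives $\nm{\Psi(0)}_{5/3}\lesssim\eps$. By the Hausdorff--Young inequality, the initial data also contribute $O(\eps\lambda^{9/5})$.

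So $\nm{\mathcal JE^\circ}_\infty\lesssim\eps\ell^{-7/4}$, and interpolation with $L^2$ gives $\nm{\mathcal JE^\circ}_{5/2}\lesssim\eps\ell^{-7/20}\le\eps\ell^{-3/10-\alpha}$. It remains to note that $\nm{f-\mathcal Jf}\lesssim\ell^{1-\alpha}\nm{\partial f}$.
\end{proof}

We will use one special case twice. Let $f$ be supported in $B_{5\ell}$ and put $y=\partial_a\Delta_0^{-1}f$. Then $\nm{\partial y}\lesssim\nm f$ and $\nm y_{5/3}\lesssim\nm f_{15/14}\lesssim\ell^{13/10}\nm f$. If $\chi$ is $1$ or a cutoff function adapted to $B_{5\ell}$, it follows that
\begin{equation}\label{e:low2}
|(E^\circ,\chi y)|\lesssim\eps\ell^{1-\alpha}\nm f\,.
\end{equation}

\subsection{Quantisation of the energy}

\begin{lemma}\label{l:quant}
There is a finite set $\Sigma\subset\RR$, depending only on $G$, $\mu$ and a bound for $\nm F$, with the following property. For every time and every ball $B_R$ with $R$ sufficiently large, there is a function $\chi$ with $1_{B_R}\le\chi\le1_{B_{2R}}$ and
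\begin{equation}
\dist\Bigl(\int\chi e,\Sigma\Bigr)\lesssim R^{-1/2}+\eps\,.
\end{equation}
\end{lemma}
\begin{proof}
Between the radii $R$ and $2R$ there is an annulus of width comparable to $R$ which misses $K$. We take $\chi$ radial, with gradient $O(1/R)$ supported in that annulus.

Off $K$, the map $n$ reduces the bundle to the maximal torus. The projection of $A$ to this reduction has curvature $f=F_A^\circ+\varpi_{\tPhi}(d_A\tPhi,d_A\tPhi)$, where $\varpi$ is an invariant $\ft$-valued $2$-form near $\cO$. This is 't~Hooft's electromagnetic tensor. Multiplying $\varpi$ by $\vartheta$ extends $f$ to $\RR^3$, with $|d_0f|\lesssim|F||\nabla\tPhi|+|\nabla\tPhi|^3$. The period $\kappa$ of $f$ on the spheres of the annulus thus lies in a bounded part of a fixed lattice. Let $\Sigma$ be the set of possible values of $\langle\mu,\kappa\rangle$.

Put $\pi(\xi)=\vartheta(\xi)(h(\xi)-\mu)$. Off $K$ we have $|\Phi-n\mu|\le|\zeta|+|\pi(\tPhi)|$. Integrating \eqref{e:alg} by parts gives
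\[
\Bigl|\int\chi e-\langle\mu,\kappa\rangle\Bigr|\lesssim\eps^2+R^{-1}\bigl(1+\nm{\pi(\tPhi)}_{L^2(B_{2R})}\bigr)\,.
\]
Now $\Delta\tPhi=-\nabla_a(2F^+_{a4}-\nabla_a\zeta)$, so $\Delta_0\pi(\tPhi)=f_1+\dv f_2$ with $\nm{f_1}_1\lesssim1$ and $\nm{f_2}\lesssim\eps$. As $\pi(\tPhi)\in L^6$, it equals the Newtonian potential of the right-hand side. It is thus the sum of a term which is $O(1)$ in weak $L^3$ and a term which is $O(\eps)$ in $L^6$. Its norm in $L^2(B_{2R})$ is $O(R^{1/2}+\eps R)$, as required.
\end{proof}

\section{The linearised problem}\label{s:lin}

We invert the linearised Bogomolny operator $2d^+$ in two ways: exactly, when $\eps$ is small, and approximately, for sources in a quiet ball. We then apply both to the stress-energy tensor.

\subsection{A right inverse}

\begin{lemma}\label{l:inv}
If $\eps$ is sufficiently small, then $2d^+$ has a right inverse $\cG$ on self-dual forms such that, for a time-dependent form $R$,
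\begin{equation}
\nm{\cG R}\lesssim\nm R_*\,,\qquad\nm{\partial_t(\cG R)}\lesssim\nm{\dot R}_*+\eps\bigl(\nm R_*+\nm R\bigr)\,.
\end{equation}
\end{lemma}
\begin{proof}
On self-dual forms, $2d^+d^*\sigma=\Delta\sigma+\{F^+,\sigma\}$. By \eqref{e:mult}, we have $2\nm{d^*\sigma}^2\ge(1-O(\eps))\nm\sigma_\cH^2$. We can therefore solve $2d^+d^*\sigma=R$ with $\nm\sigma_\cH\lesssim\nm R_*$, and we put $\cG R=d^*\sigma$. Applying \eqref{e:ell} and absorbing the term $\eps\nm\sigma_\infty$ gives $\nm{\nabla^2\sigma}+\nm\sigma_\infty\lesssim\nm R_*+\nm R$.

Differentiating in time, we find $\partial_t(\cG R)=d^*\dot\sigma+\{E,\sigma\}$ and
\[
2d^+d^*\dot\sigma=\dot R+\{E,d^*\sigma\}+d^+\{E,\sigma\}\,.
\]
The claim follows from $\nm{\{E,\sigma\}}\lesssim\eps\nm\sigma_\infty$ and $\nm{\{E,d^*\sigma\}}_*\lesssim\eps\nm{\nabla^2\sigma}$, the latter by \eqref{e:mult}.
\end{proof}

\subsection{The hybrid parametrix}

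\begin{definition}
For a smooth compactly supported section $X$ we put
\begin{equation}
\cQ_aX=ny_a+\nabla_a\phi\,,\qquad y_a=\partial_a\Delta_0^{-1}X^\circ\,,\qquad\phi=L^{-1}X^\perp\,.
\end{equation}
The \emph{remainders} of $X$ are $\nabla_a\cQ_aX+X$ and $\nabla_a\cQ_bX-\nabla_b\cQ_aX$.
\end{definition}

The operator $\cQ$ replaces $\nabla\Delta^{-1}$. Its advantage is that the large potential $\Delta_0^{-1}X^\circ$ only appears differentiated.

\begin{proposition}\label{p:par}
Let $X(t)$ be supported in $B_r$, with $\ell\le r\le5\ell$, and consider a time at which $B_\ell$ is quiet. Write $Y=\cQ X$, $U=\RR^3\setminus B_{2r}$ and $N=\nm{\dot X}_*+\theta\nm X$, and let $R$ be any remainder of $X$. Then
\begin{gather}
\nm Y_\cH+\nm{Y-ny}\lesssim\nm X\,,\quad\nm R+\nm R_*\lesssim\eta\nm X\,,\quad\nm R_{L^2(U)}\lesssim\ell^{-1/2}\nm X\,,\label{e:p1}\\
\nm{\dot Y}\lesssim N\,,\qquad\nm{\dot R}_*\lesssim\eta N+\theta\nm X\,.\label{e:p2}
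\end{gather}
On $U$ we have, for $s=0,1$,
\begin{equation}\label{e:p3}
|\partial^s\dot y|\lesssim N\ell^{1/2}|x-x_0|^{-2-s}\,,\qquad\nm{\dot Y-n\dot y}_{L^2(U)}\lesssim\ell^{-1/2}\bigl(N+\eps\nm X\bigr)\,.
\end{equation}
\end{proposition}
\begin{proof}
We estimate each product separately on $B_{2r}$, where we use the local bounds in \eqref{e:coef}, and on $U$, where we use the global ones and the decay of $y$ and $\phi$.

Let $\chi$ be a cutoff function equal to $1$ on $B_r$ and supported in $B_{2r}$, and put $\phi'=(1-\chi)\phi$. Then
\begin{equation}\label{e:phiprime}
L\phi'=2\,\partial_a\chi\,\nabla_a\phi-(\Delta_0\chi)\phi\,.
\end{equation}
Lemma~\ref{l:hyb} and the explicit kernel of $\Delta_0^{-1}$ give
\begin{equation}\label{e:yphi}
\nm{\partial y}+\nm y_6+\nm\phi_{H^2}+\ell^{1/2}\nm y_{L^\infty(U)}+\ell\nm{\phi'}_{H^2}\lesssim\nm X\,.
\end{equation}
This gives the first bound in \eqref{e:p1}. The remainders are
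\begin{equation}\label{e:rem}
(\nabla_an)y_a+n\phi^\circ\qquad\text{and}\qquad(\nabla_an)y_b-(\nabla_bn)y_a+[F_{ab},\phi]\,.
\end{equation}
The terms $(\nabla n)y$ are $O(\eta\nm X)$ in $L^2$ and have no massless component off $K$. The term $[F,\phi]$ is $O(\eta\nm X)$ in $L^{6/5}\cap L^2$. Since $n^*X^\perp=0$, applying $n^*$ to $L\phi=X^\perp$ gives
\begin{equation}\label{e:phio}
(1+\Delta_0)\phi^\circ=(1-n^*n)\phi^\circ-(\nabla_an)^*\nabla_a\phi-\partial_a\bigl((\nabla_an)^*\phi\bigr)\,.
\end{equation}
The first term on the right is supported in $K\subset U$. The operators $(1+\Delta_0)^{-1}$ and $(1+\Delta_0)^{-1}\partial_a$ map $L^{6/5}$ to $L^{6/5}\cap L^2$, so $\phi^\circ$ is $O(\eta\nm X)$ in the latter space. This proves the second bound in \eqref{e:p1}. The third is immediate from \eqref{e:yphi} and \eqref{e:rem}.

We turn to time derivatives. As $\nabla n$ is bounded in $L^3$, the maps $n\colon\dot H^1\to\cH$ and $1-nn^*\colon H^1\to\cH$ are bounded. Also $\nm{|\dot n||X|}_{6/5}\lesssim\theta\nm X$. Hence $\partial_t(X^\circ)$ is $O(N)$ in $\dot H^{-1}$, and $\partial_t(X^\perp)$ is $O(N)$ in $H^{-1}$. The first fact gives $\nm{\dot y}\lesssim N$. Pairing $\partial_t(X^\circ)$ with the kernel of $\partial\Delta_0^{-1}$, cut off to $B_{3r/2}$, gives the pointwise bound in \eqref{e:p3}, and so $\nm{\dot y}_{L^3(U)}\lesssim\ell^{-1/2}N$.

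Next, $\dot L\phi=-\nabla_a[E_a,\phi]-[E_a,\nabla_a\phi]+\partial_t(nn^*)\phi$ is $O(\theta\nm X)$ in $H^{-1}$. Differentiating $L\phi=X^\perp$ and \eqref{e:phiprime}, we get
\begin{equation}\label{e:phidot}
\nm{\dot\phi}_{H^1}\lesssim N\,,\qquad\nm{\dot\phi'}_{H^1}\lesssim\ell^{-1}\bigl(N+\eps\nm X\bigr)\lesssim\ell^{-1/2}N\,.
\end{equation}
Since $\dot Y=n\dot y+\dot ny+\nabla\dot\phi+[E,\phi]$, both bounds on $\dot Y$ follow.

It remains to differentiate \eqref{e:rem}. The terms $(\nabla n)\dot y$ and $[F,\dot\phi]$ are $O(\eta N)$ in $L^{6/5}$. For the next two terms, take $Z$ with $\nm Z_\cH=1$. Since $\dot F=dE$,
\[
|([\dot F,\phi],Z)|\lesssim\int|E|\bigl(|\nabla\phi||Z|+|\phi||\nabla Z|\bigr)\lesssim\theta\nm X\,.
\]
Off $K$, differentiating \eqref{e:offK} gives $n^*\partial_t\nabla n=-\dot n^*\nabla n$. Therefore
\[
|((\partial_t\nabla n)y,Z)|\lesssim\int|y|\Bigl(|\partial_t\nabla n|\bigl(|Z^\perp|+1_K|Z|\bigr)+|\dot n||\nabla n||Z|\Bigr)\lesssim\theta\nm X\,.
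\]
Here we used $y\in L^6$ and $Z^\perp\in L^3$ on $B_{2r}$, and $y\in L^\infty$ and $Z^\perp,1_KZ\in L^2$ on $U$.

Lastly, the time derivatives of the three products on the right of \eqref{e:phio} are bounded by a constant times
\[
1_K\bigl(|\dot\phi|+|\dot n||\phi|\bigr)+|\nabla n|\bigl(|\dot\phi|+|\nabla\dot\phi|+|E||\phi|\bigr)+|\partial_t\nabla n|\bigl(|\phi|+|\nabla\phi|\bigr)\,.
\]
This is $O(\eta N+\theta\nm X)$ in $L^{6/5}$, and hence so is $\partial_t(\phi^\circ)$. Together with $\nm{\dot n\phi^\circ}_{6/5}\lesssim\eps\eta\nm X$, this completes the proof.
\end{proof}

\subsection{Positivity of the stress-energy tensor}

In this subsection we work at a time at which $B_\ell$ is quiet and $\eps t\le\ell^2$. We write $\approx$ for equality up to
\begin{equation}
O\bigl(\eta\theta^2+\eps^2\ell^{-\alpha}\bigr)\,.
\end{equation}
The first step is to find a local potential for the electric field.

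\begin{lemma}\label{l:pot}
There is a $2$-form $\beta$, independent of the orientation, such that
\begin{equation}
\begin{gathered}
\nm\beta_\cH\lesssim\theta\,,\qquad\nm\beta_{L^2(B_{3\ell})}\lesssim\eps\ell^{1-\alpha}\,,\\
\nm{d\beta}+\nm{d^*\beta-E}_{L^2(B_{3\ell})}\lesssim\eta\theta+\eps\ell^{-\alpha}\,.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi$ equal $1$ on $B_{4\ell}$ and be supported in $B_{5\ell}$. Put $\psi_{ab}=\cQ_a(\chi E_b)$, $\beta_{ab}=\psi_{ab}-\psi_{ba}$ and $z=\psi_{aa}$. By \eqref{e:p1} we have $\nm\psi_\cH\lesssim\theta$. By \eqref{e:p1} and the dual of \eqref{e:low2} we have $\nm\psi_{L^2(B_{4\ell})}\lesssim\eps\ell^{1-\alpha}$.

Both $d\beta$ and $d^*\beta-\chi E-dz$ are sums of remainders, so they are $O(\eta\theta)$ in $L^2$. Let $\chi_1$ equal $1$ on $B_{3\ell}$ and be supported in $B_{4\ell}$, and pair the second expression with $d(\chi_1^2z)$. The term containing $E$ vanishes because $d^*E=0$. By \eqref{e:mult},
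\[
|(d^*\beta,d(\chi_1^2z))|=|(\beta,[F,\chi_1^2z])|\lesssim\eta\theta\nm{\chi_1z}_\cH\,.
\]
Since $(dz,d(\chi_1^2z))=\nm{\chi_1z}_\cH^2-\nm{z\,\partial\chi_1}^2$, we obtain $\nm{\chi_1z}_\cH\lesssim\eta\theta+\eps\ell^{-\alpha}$.
\end{proof}

Two rules follow. First, in an integral which is quadratic in $\beta$ and has a weight varying on the scale $\ell$, terms in which one derivative falls on the weight and the other on $\beta$ are $\approx0$. Second, suppose that $\omega$ and $\omega'$ are forms of size $O(\theta)$ in $\cH$ and that one of them is supported in $B_\ell$. Then the Weitzenb\"ock formula and \eqref{e:mult} give
\begin{equation}\label{e:weitz}
(\nabla\omega,\nabla\omega')\approx(d\omega,d\omega')+(d^*\omega,d^*\omega')\,.
\end{equation}

The next lemma trades quadratic expressions in $F$ for the same expressions in $\nabla\beta$.

\begin{lemma}\label{l:equi}
Let $\rho$ be a smooth time-independent field of linear maps $\Lambda^2\to\Lambda^+$ supported in $B_\ell$. Put $W=\rho F$, $w_b=-\cQ_aW_{ab}$ and $R=2d^+w-W$. Then $R$ is a constant linear combination of remainders of components of $W$, and $|(E,w)|\lesssim\eps\ell^{1-\alpha}\nm\rho_\infty$. If $|\rho|+\ell|\partial\rho|\lesssim1$, then $\nm W\lesssim\eta$, $\nm{\dot W}_*\lesssim\theta$ and
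\begin{equation}\label{e:equi}
(F^+,\rho F)+(F^+,R)+\frac{d}{dt}(E,w)\approx(\nabla_c\beta^+,\rho\nabla_c\beta)\,.
\end{equation}
\end{lemma}
\begin{proof}
The statement about $R$ is the symbol identity behind $2d_0^+d_0^*=\Delta_0$ on self-dual forms. The bound on $(E,w)$ follows from \eqref{e:low2} and \eqref{e:p1}. The bound on $W$ is clear, and that on $\dot W=\rho\,dE$ follows by integrating by parts. So Proposition~\ref{p:par} applies to $W$ with $r=\ell$ and $N\lesssim\theta$.

By \eqref{e:ymh}, the left-hand side of \eqref{e:equi} equals $(E,\dot w)$. Let $\chi$ equal $1$ on $B_{2\ell}$ and be supported in $B_{3\ell}$, and write
\[
(E,\dot w)=((1-\chi)E,\dot w)+(\chi E-2d^*(\chi\beta^+),\dot w)+(\chi\beta^+,2d^+\dot w)\,.
\]
For the first term we use \eqref{e:p3}. It allows us to replace $\dot w$ by its part of the form $n\dot y$, and it shows that $f=(1-\chi)\dot y$ satisfies $\ell\nm{\partial f}+\ell^{-3/10}\nm f_{5/3}\lesssim\theta$. So this term is $\approx0$ by Lemma~\ref{l:low}. The second term is $\approx0$ by Lemma~\ref{l:pot}, because $2d^*\beta^+=d^*\beta\pm\star d\beta$ and $\nm{\dot w}\lesssim\theta$.

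In the third term we have $2d^+\dot w=\rho\,dE+\dot R+\{E,w\}$. The last two summands contribute $O(\eta\theta^2)$, by \eqref{e:p2} and \eqref{e:mult}. Putting $\omega=\rho^*\beta^+$ and using Lemma~\ref{l:pot} and \eqref{e:weitz}, we conclude that
\[
(E,\dot w)\approx(d^*\omega,E)\approx(d^*\omega,d^*\beta)+(d\omega,d\beta)\approx(\nabla\omega,\nabla\beta)\approx(\nabla_c\beta^+,\rho\nabla_c\beta)\,.\qedhere
\]
\end{proof}

\begin{theorem}\label{t:pos}
To each smooth, compactly supported field $S$ of symmetric $4\times4$ matrices on $\RR^3$ one can associate $C^1$ functions of time $\cR_S$ and (for small $\eps$) $\cR'_S$, linear in $S$, with the following properties. Suppose that $S$ is supported in a ball $B_\ell$ which is quiet at time $t$.
\begin{enumerate}
\item[(a)] If $t\le\ell^2$, then $|\cR_S|\lesssim\ell^{1-\alpha}\nm S_\infty$. If moreover $S\ge0$ and $|S|+\ell|\partial S|\le1$, then
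\begin{equation}
\int S_{IJ}T^{IJ}+\frac{d}{dt}\cR_S\ge-C(\eta^3+\ell^{-\alpha})\,.
\end{equation}
\item[(b)] If $\eps$ is sufficiently small, $\eps t\le\ell^2$ and $S_{0I}=0$, then $|\cR'_S|\lesssim\eps\ell^{1-\alpha}\nm S_\infty$. If moreover $S\ge0$ and $|S|+\ell|\partial S|\le1$, then
\begin{equation}
\int S_{il}T^{il}+\frac{d}{dt}\cR'_S\ge-C\eps^2(\eta+\ell^{-\alpha})\,.
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
We first remove the term $(F^+,R)$ from \eqref{e:equi}. For (a) we regard the solution as having size $1$, so that $\theta=\eta$. Then \eqref{e:p1} gives $|(F^+,R)|\lesssim\eta^3+\ell^{-1/2}$. For (b) we write
\[
(F^+,R)=(2d^*F^+,\cG R)=-\frac{d}{dt}(E,\cG R)+(E,\partial_t(\cG R))\,.
\]
By Lemma~\ref{l:inv} and Proposition~\ref{p:par}, we have $|(E,\cG R)|\lesssim\eps\nm\rho_\infty$, and the last term is $O(\eps^2\eta)$.

The functions $\cR_S$ will be sums of terms $(E,w)$, and the functions $\cR_S'$ sums of terms $(E,w-\cG R)$, with $\rho$ depending linearly and algebraically on $S$. They do not depend on the choice of ball. Write $\simeq$ for equality up to derivatives of such terms and the error allowed in the statement.

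Let $f$ be a function supported in $B_\ell$ with $|f|+\ell|\partial f|\lesssim1$, and let $\nu\in\RR^3$ be a constant unit vector. By \eqref{e:alg} and Lemma~\ref{l:equi},
\[
\int f\,\nu_i\nu_lT^{il}\simeq\int f\Bigl(|\nabla\iota_\nu\beta|^2-\tfrac12|\nabla\beta|^2-|\iota_\nu E|^2+\tfrac12|E|^2\Bigr)\,.
\]
We have $d\iota_\nu\beta=\nabla_\nu\beta-\iota_\nu d\beta$ and $d^*\iota_\nu\beta=-\iota_\nu d^*\beta$. So \eqref{e:weitz} and Lemma~\ref{l:pot} give
\begin{equation}\label{e:gaff}
\int f|\nabla\beta|^2\approx\int f|E|^2\,,\qquad\int f|\nabla\iota_\nu\beta|^2\approx\int f\bigl(|\nabla_\nu\beta|^2+|\iota_\nu E|^2\bigr)\,.
\end{equation}
Hence $\int f\,\nu_i\nu_lT^{il}\simeq\int f|\nabla_\nu\beta|^2$. Six fixed matrices $\nu\otimes\nu$ form a basis of the symmetric $3\times3$ matrices, so
\[
\int S_{il}T^{il}\simeq\int S_{il}\langle\nabla_i\beta,\nabla_l\beta\rangle\,.
\]
This proves (b).

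For (a) we may use Lemma~\ref{l:equi} with both orientations, taking $\rho F=fF^\pm$. This gives $\int f|F|^2\simeq\int f|\nabla\beta|^2$, and so $\int fe\simeq\int f|F|^2$ by \eqref{e:gaff}. The Bianchi identity gives $d\iota_iF=\nabla_iF$. Using Lemma~\ref{l:pot} and integrating by parts twice, we find
\[
\int fP_i\approx-\int f\langle\iota_iF,d^*\beta\rangle\approx-\int f\langle\nabla_iF,\beta\rangle\approx\int f\langle F,\nabla_i\beta\rangle\,.
\]
With $\beta_0=F$ and $\beta_i=\nabla_i\beta$, we have shown that $\int S_{IJ}T^{IJ}\simeq\int S_{IJ}\langle\beta_I,\beta_J\rangle\ge0$.
\end{proof}

If $S$ depends on time, the derivative in the theorem is taken with $S$ frozen. By linearity, it differs from the total derivative by $\cR_{\dot S}$ or $\cR'_{\dot S}$.

\section{The geodesic approximation}\label{s:main}

We treat three ranges of time. The collision happens on a time scale $1/\eps$. Theorem~\ref{t:pos}(b) then carries us to a large power of $1/\eps$, and Theorem~\ref{t:pos}(a) covers all later times. We begin with the first and last ranges.

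\subsection{The collision}

For $\SU(2)$, the following is a version of Stuart's theorem \cite{Stu94}. We include a proof since we need it in these norms and for all $G$. In this subsection constants may depend on $\gamma$ and $\tau_0$.

\begin{proposition}\label{p:finite}
Let $\A_\eps$ be launched along a geodesic $\gamma$, and evaluate $m$ and $u$ at $\tau=\eps t$. For every $\tau_0$, the expression in \eqref{e:launch} and $\nm{F-F_m}$ tend to $0$ uniformly for $0\le t\le\tau_0/\eps$.
\end{proposition}
\begin{proof}
Differentiating \eqref{e:geo} gives $d_m^*u'=0$ and $d_m^+u'=\{u,u\}$. Since $u'$ is also orthogonal to the kernel, the Hodge decomposition gives $u'=-2d_m^*\sigma_0$ for a self-dual form $\sigma_0$ in the space $\cH$ of $m$. By \eqref{e:ell}, $\sigma_0$ is bounded. Given $\lambda>0$, we cut off, mollify and use a partition of unity in $\tau\in[0,\tau_0]$. This gives a smooth compactly supported self-dual form $\sigma(\tau)$ with $\nm{u'+2d_m^*\sigma}\le\lambda$ and with $\nm\sigma_\infty$ bounded independently of $\lambda$.

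Put $\xi=\A_\eps-m$ and $w=-\cG(2d^+u)$. Since $d^+u=\{\xi,u\}$ and $u,u'\in L^2\cap L^\infty$, Lemma~\ref{l:inv} gives $\nm w\lesssim\nm\xi$ and $\nm{\dot w}\lesssim\nm{\dot\xi}+\eps\nm\xi$. The forms $y=E-\eps(u+w)$ and $z=F^+-\eps^2\sigma$ satisfy
\[
\dot y=-2d^*z-\eps^2(u'+2d^*\sigma)-\eps\dot w\,,\qquad\dot z=d^+y-\eps^3\sigma'\,,\qquad\dot\xi=y+\eps w\,.
\]
Here $\nm{u'+2d^*\sigma}\lesssim\lambda+\nm\xi$. So $Z=(\nm y^2+2\nm z^2+\eps^2\nm\xi^2)^{1/2}$ satisfies $\dot Z\le C\eps Z+C\eps^2\lambda+C_\lambda\eps^3$. As $Z(0)=o(\eps)$ and $\lambda$ is arbitrary, Gr\"onwall's inequality gives $Z=o(\eps)$. This is the first claim.

By \eqref{e:alg} we have $\nm F^2-\nm{F_m}^2=2\nm{F^+}^2$. Since $d_m^*F_m=0$ and $F_m$ is bounded, $|(F-F_m,F_m)|\lesssim\nm\xi^2$. The second claim follows.
\end{proof}

\subsection{Late times}\label{ss:late}

Fix a unit vector $\nu$ and a speed $s\in[-1,1]$, put $z=x\cdot\nu-st$, and define
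\begin{equation}
\Pi(t,b)=\int_{z>b}(P\cdot\nu-se)\,.
\end{equation}
Up to a constant factor, this is the momentum beyond a moving wall, measured in the frame of the wall. We would like it to be almost increasing. For a prescribed wall, the cubic error in Theorem~\ref{t:pos}(a) need not be integrable in time. We therefore choose the wall by a maximisation which keeps it away from concentrations of energy. We fix $\delta=10^{-3}$.

\begin{proposition}\label{p:late}
There is a constant $C$ such that, for each $t\ge C$, there is a weighted average $\overline\Pi(t)$ of the values $\Pi(t',b')$ with $|t'-t|+|b'|\le Ct^{1-\delta}$, satisfying
\begin{equation}
\overline\Pi(t_2)\ge\overline\Pi(t_1)-Ct_1^{-\delta}\qquad\text{for }t_2\ge t_1\ge C\,.
\end{equation}
\end{proposition}
\begin{proof}
By conservation of energy, there is a uniformly Lipschitz function $U(t,b)$ with $U_t=\Pi$ and $U_b=-\int_{z>b}e$. With $N=(-s,\nu)$, its second derivatives are
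\[
U_{bb}=\int_{z=b}e\,,\qquad U_{tt}=\int_{z=b}N_IN_JT^{IJ}\,,\qquad|U_{tt}|+|U_{tb}|\lesssim U_{bb}\,.
\]
Put $\ell=t^{1-5\delta}$ and $\omega=t^{\delta-1}$. Let $\varrho$ be a smooth probability density supported in $(-1,1)^2$, and define
\[
\overline U(t,b)=\iint U(t+\ell t',b+\ell b')\varrho(t',b')\,dt'\,db'\,,\qquad H(t,b)=\overline U(t,b)-\tfrac12\omega b^2\,.
\]
For each $t$, choose a maximum point $b=b(t)$ of $H(t,\cdot)$. There we have $|b|\lesssim t^{1-\delta}$ and $\overline U_{bb}\le\omega$. We claim that, for large $t$,
\begin{equation}\label{e:Htt}
H_{tt}(t,b(t))\ge-Ct^{-1-\delta}\,.
\end{equation}

The terms of $H_{tt}$ in which $\ell$ or $\omega$ is differentiated are $O(\dot\ell\omega+|\ddot\ell|+\ddot\omega b^2)=O(t^{-1-\delta})$. What remains is $\ell^{-2}\iint fN_IN_JT^{IJ}$, integrated over space and time. Here $f\ge0$ is bounded, varies on the scale $\ell$, and is supported where $|z-b|\le\ell$ and the time lies in $[t-\ell,t+\ell]$.

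By maximality, $\overline U(t,b+h)+\overline U(t,b-h)-2\overline U(t,b)\le\omega h^2$ for all $h$. Taking $h=100\ell$, we find a time in $[t-\ell,t+\ell]$ at which the slab $|z-b|\le50\ell$ has energy $O(\omega\ell)=O(t^{-4\delta})$. By finite speed of propagation, the same bound holds for the slab $|z-b|\le40\ell$ throughout that interval.

Use a partition of unity to split the part of $f$ in $|x|\le3t$ into $O(t^2/\ell^2)$ pieces, supported in balls of radius $\ell$. We choose the balls so that their twentyfold enlargements lie in the last slab and have bounded overlap. They are then quiet, and their values of $\eta^3$ sum to $O((\omega\ell)^{3/2}+t^2\ell^{-2}\ell^{-3/2})$. Apply Theorem~\ref{t:pos}(a) to each piece multiplied by $N\otimes N$, and integrate in time. There are no boundary terms, and $\cR_{\dot S}=O(\ell^{-\alpha})$. The energy in $|x|\ge3t$ is $O(1/t)$, by \eqref{e:size} and finite speed of propagation. Altogether,
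\[
\ell^{-2}\iint fN_IN_JT^{IJ}\ge-C\ell^{-1}\bigl((\omega\ell)^{3/2}+t^2\ell^{-2-\alpha}+t^{-1}\bigr)\ge-Ct^{-1-\delta}\,,
\]
since $\alpha(1-5\delta)>16\delta$. This proves \eqref{e:Htt}.

For large $C'$, consider the continuous function $\max_bH(t,b)-C't^{1-\delta}$. By \eqref{e:Htt}, it is touched from below at each point by a function with positive second derivative there. Its difference with a linear function thus has no interior local maximum, so it is convex. The slopes of the touching functions are subgradients, and hence non-decreasing in $t$. These slopes are
\[
\iint\Pi(t+\ell t',b(t)+\ell b')\varrho(t',b')\,dt'\,db'+O\bigl(\dot\ell+|\dot\omega|b(t)^2+t^{-\delta}\bigr)\,.
\]
The error is $O(t^{-\delta})$, and we take $\overline\Pi(t)$ to be the integral.
\end{proof}

\subsection{All times}

Let $\gamma$ be a scattering geodesic and put $M=\sum_jM_j$. Fix $r>0$ such that, in each of the three coordinates, any two of the $v_j$ either agree or differ by at least $16r$. Let $\Omega_j=B(\eps tv_j,4r\eps t)$, let $\Omega_0$ be the complement of these balls, and define
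\begin{equation}
D(t)^2=\sum_{j=1}^k\nm{E+\eps\iota_{v_j}F}_{L^2(\Omega_j)}^2+\nm E_{L^2(\Omega_0)}^2+2\nm{F^+}^2\,.
\end{equation}
A pair translating with velocity $\eps v$ has $E=-\eps\iota_vF$. So $D^2/2$ measures the energy of everything other than the predicted motion, including all radiation.

\begin{theorem}\label{t:main}
There is $q_0>0$, depending only on $G$, $\mu$ and the $M_j$ and $v_j$, such that the following holds. If $\gamma$ has defect $q\le q_0$ and $\A_\eps$ is launched along $\gamma$, then
\begin{gather}
\limsup_{\eps\to0}\;\sup_{t\ge0}\;\dist\bigl([e(t)]_{\eps t},[e_{m(\eps t)}]_{\eps t}\bigr)\le\sqrt{2M}\,q\,,\label{e:main1}\\
\lim_{\tau_0\to\infty}\;\limsup_{\eps\to0}\;\sup_{t\ge\tau_0/\eps}\;\eps^{-1}D(t)\le q\,.\label{e:main2}
\end{gather}
In particular, both expressions vanish when $\gamma$ is neutral.
\end{theorem}
\begin{proof}
Put
\[
M_j(t)=\int_{\Omega_j}e\,,\qquad p_j(t)=\int_{\Omega_j}P\,,\qquad\Theta(t)=\sum_jv_j\cdot p_j(t)\,.
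\]
Take $\tau_0$ in a sequence tending to infinity which realises the upper limit in Lemma~\ref{l:geomom}, and put $t_0=\tau_0/\eps$. We write $o(1)$ for a quantity which tends to $0$, uniformly in $t$, when first $\eps\to0$ and then $\tau_0\to\infty$. Constants may depend on the $M_j$ and $v_j$, but not on $\tau_0$. Proposition~\ref{p:finite} gives
\begin{equation}\label{e:start}
\dist\Bigl([e(t_0)]_{\tau_0},\sum_jM_j\delta_{v_j}\Bigr)=o(1)\,,\qquad\Theta(t_0)\ge\eps\Bigl(\sum_jM_j|v_j|^2-o(1)\Bigr)\,.
\end{equation}

The total energy is $M+O(\eps^2)$. Let $\Sigma$ be the set given by Lemma~\ref{l:quant} for $\nm F^2\le2M+1$. Choose $e_0>0$ such that every non-zero number $M-s_1-\dots-s_k$ with $s_j\in\Sigma$ has modulus at least $2e_0$. We argue by continuity, on a time interval starting at $t_0$ on which
\begin{equation}\label{e:boot}
\text{the energy outside }\textstyle\bigcup_jB(\eps tv_j,r\eps t)\text{ is at most }e_0\,.
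\end{equation}

\emph{Step 1: the energy between the monopoles.} Put $\sigma(t)=(\eps t)^{-1/2}+\eps$. Applying Lemma~\ref{l:quant} to the balls in \eqref{e:boot} gives functions $\chi_j$. By the choice of $e_0$, we have $\int(1-\sum_j\chi_j)e\lesssim\sigma$. So the energy outside the doubled balls is $O(\sigma)$. Applying the lemma to the doubled balls then shows that $M_j(t)$ is within $O(\sigma)$ of an element of $\Sigma$. By continuity, this element does not depend on $t$. Hence, for $t'\ge t$,
\begin{equation}\label{e:far}
\int_{\Omega_0}e\lesssim\sigma(t)\,,\qquad\int_{\Omega_0}|P|\lesssim\eps\sigma(t)^{1/2}\,,\qquad|M_j(t')-M_j(t)|\lesssim\sigma(t)\,.
\end{equation}
In particular, $M_j(t)=M_j+o(1)$.

\emph{Step 2: times up to $t_1=\eps^{-2/\delta}$.} The convex function $g_0(y)=\max_j(v_j\cdot y-\frac12|v_j|^2)$ is affine on each $B(v_j,8r)$. Let $g(y)$ be the average of $g_0(Ky+b)$ against a smooth probability density on affine maps $(K,b)$, supported close to the identity and with mean the identity. Then $g$ is smooth and convex, and $\partial g=v_j$ on $B(v_j,5r)$. A derivative in $y$ can be traded for a derivative in $(K,b)$ of size $O(1/(1+|y|))$. Integrating by parts, we get $|\partial^sg|\lesssim(1+|y|)^{1-s}$ for $s=1,2,3$.

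Put $V=(\partial g)(x/\eps t)$ and $S_{il}=\partial_iV_l$. Then $S\ge0$ and
\[
\frac{d}{dt}\int V\cdot P=\int S_{il}T^{il}+\int\dot V\cdot P\,.
\]
The field $\dot V$ is $O(1/t)$ and supported in $\Omega_0$, so the last term is $O(\eps\sigma^{1/2}/t)$.

Cover the support of $\partial^2g$ by balls with centres $y_h$ and radii a small fixed multiple of $1+|y_h|$, with boundedly many in each dyadic shell. We arrange that their twentyfold enlargements miss the balls $B(v_j,4r)$. A partition of unity in $y$ writes $S=\sum_hS_h$, where $S_h\ge0$ is supported in a ball of radius $\ell_h$ comparable to $\eps t(1+|y_h|)$, and
\[
|S_h|+\ell_h|\partial S_h|+t|\dot S_h|\lesssim\ell_h^{-1}\,.
\]
By \eqref{e:far} these balls have $\eta\lesssim\sigma^{1/2}$, so they are quiet. Also $\eps t\le\ell_h^2$ when $\tau_0$ is large. Theorem~\ref{t:pos}(b) gives $|\cR'_{S_h}|\lesssim\eps\ell_h^{-\alpha}$ and, with the total time derivative,
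\[
\int(S_h)_{il}T^{il}+\frac{d}{dt}\cR'_{S_h}\ge-C\eps^2\ell_h^{-1}(\sigma^{1/2}+\ell_h^{-\alpha})-C\eps t^{-1}\ell_h^{-\alpha}\,.
\]
The errors sum over $h$ to $O(\eps t^{-1}((\eps t)^{-\alpha}+\eps^{1/2}))$. Integrating in time and using \eqref{e:far}, we obtain
\begin{equation}\label{e:mid}
\Theta(t)\ge\Theta(t_0)-C\eps\bigl(\tau_0^{-\alpha}+\eps^{1/2}\lvert\log\eps\rvert\bigr)\qquad\text{for }t\le t_1\,.
\end{equation}

\emph{Step 3: times after $t_1$.} Now $\sigma\lesssim\eps$ and $t^{1-\delta}\le\eps^2t$. Let $\nu$ be a coordinate vector and let $s_0$ be the midpoint of two consecutive distinct values of $v_j\cdot\nu$. We use Proposition~\ref{p:late} with $s=\eps s_0$.

At time $t$ the slab $|z|\le4r\eps t$ lies in $\Omega_0$. By finite speed of propagation, the slab $|z|\le2r\eps t$ has energy $O(\eps)$ at all times $t'$ with $|t'-t|\le Ct^{1-\delta}$. At these times $\Pi(t',b)$ varies by $O(\eps^{3/2})$ over $|b|\le2r\eps t$. A smooth average of it over this range of $b$ has time derivative $O(1/t)$. It follows that
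\[
\overline\Pi(t)=\Pi(t,0)+O(\eps^{3/2})=\sum_{v_j\cdot\nu>s_0}\bigl(p_j(t)\cdot\nu-\eps s_0M_j(t)\bigr)+O(\eps^{3/2})\,.
\]
Proposition~\ref{p:late} and \eqref{e:far} now give
\[
\sum_{v_j\cdot\nu>s_0}\bigl(p_j(t)-p_j(t_1)\bigr)\cdot\nu\ge-C\eps^{3/2}\,.
\]
By conservation of momentum, the corresponding sum over all $j$ is $O(\eps^{3/2})$. Summing by parts over the ordered values of $v_j\cdot\nu$, and then summing over the three coordinates, we get $\Theta(t)\ge\Theta(t_1)-C\eps^{3/2}$.

\emph{Step 4: conservation of energy.} Steps 2 and 3 show that the lower bound for $\Theta$ in \eqref{e:start} holds on our whole interval. By \eqref{e:alg}, we have $\nm{\iota_{v_j}F}_{L^2(\Omega_j)}^2=|v_j|^2M_j(t)+O(\eps)$. The conserved quantity $\nm E^2+2\nm{F^+}^2$ equals $\eps^2(\nm u^2+o(1))$. Expanding the squares in $D$, we find
\begin{equation}\label{e:D}
D^2=\nm E^2+2\nm{F^+}^2-2\eps\Theta+\eps^2\sum_j\nm{\iota_{v_j}F}_{L^2(\Omega_j)}^2\le\eps^2(q^2+o(1))\,.
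\end{equation}

\emph{Step 5: the positions.} By the polarised form of \eqref{e:alg},
\begin{equation}\label{e:transport}
\sum_j\int_{\Omega_j}|P-\eps v_je|\le\nm FD+O(\eps^2)\,.
\end{equation}
Let $\psi$ equal $|x-\eps tv_j|$ on $\Omega_j$ and $4r\eps t$ on $\Omega_0$. Then
\[
\frac{d}{dt}\int\psi e=\sum_j\int_{\Omega_j}\partial\psi\cdot(P-\eps v_je)+4r\eps\int_{\Omega_0}e\le\eps\bigl(\sqrt{2M}\,q+o(1)\bigr)\,.
\]
Together with \eqref{e:start}, this gives
\begin{equation}\label{e:pos}
\frac1{\eps t}\int\psi e\le\sqrt{2M}\,q+o(1)\,.
\end{equation}
If $\sqrt{2M}\,q_0=re_0/4$, this improves the bound in \eqref{e:boot} to $e_0/2$. So \eqref{e:boot}, and all the estimates above, hold for every $t\ge t_0$.

The supremum in \eqref{e:main2} is monotone in $\tau_0$, so \eqref{e:main2} follows from \eqref{e:D}. By \eqref{e:far} and \eqref{e:pos}, the measure $[e(t)]_{\eps t}$ is within $\sqrt{2M}\,q+o(1)$ of $\sum_jM_j\delta_{v_j}$ for all $t\ge t_0$. Definition~\ref{d:scat} and, for $t\le t_0$, Proposition~\ref{p:finite} then give \eqref{e:main1}.
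\end{proof}

\subsection{Two monopoles}

We finish with $G=\SU(2)$ and charge $2$, normalised so that one monopole has energy $4\pi$. We recall the relevant geometry \cite{AH88}, \cite[Ch.~8]{MS04}.

The centred moduli space contains a totally geodesic rounded cone, which describes monopoles moving in a plane without electric charge. Far from the tip, the energy is concentrated at two points $\pm x$, and the metric is asymptotic to the kinetic metric $8\pi|dx|^2$ of two free particles. Every non-constant geodesic $\gamma$ on the cone escapes in both directions, with $x(\tau)/\tau\to v_\pm$ as $\tau\to\pm\infty$ and $8\pi|v_\pm|^2=\nm{\gamma'}^2$. So both halves of $\gamma$ are neutral scattering geodesics. Geodesics through the tip describe head-on collisions and have $v_+\perp v_-$.

\begin{corollary}\label{c:AH}
Let $\gamma$ be a non-constant geodesic on the Atiyah--Hitchin cone, let $\A_\eps$ be launched along it, and let $\lambda>0$ be small. There are $\tau_0$ and $\eps_0>0$ such that the following holds for all $\eps<\eps_0$ and all $t\ge\tau_0/\eps$. Each of the two balls $B(\pm\eps tv_+,\lambda\eps|t|)$ has energy within $\lambda$ of $4\pi$ and momentum within $\lambda\eps$ of $\pm4\pi\eps v_+$. The same holds for all $t\le-\tau_0/\eps$ with $v_-$ in place of $v_+$.
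\end{corollary}
\begin{proof}
Apply Theorem~\ref{t:main} and \eqref{e:transport}, with $q=0$, to the solution and to its time reversal.
\end{proof}

In particular, the field equations have solutions in which two monopoles come in from infinity, collide head-on and escape to infinity. As $\eps\to0$, their deflection tends to a right angle and the ratio of their outgoing and incoming speeds tends to $1$.

\end{document}
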